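\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\sm}{\wedge}
\newcommand{\mm}{/\!\!/}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\Si}{\Sigma}
\newcommand{\wt}{\widetilde}

\title[Smith--Toda complexes and Greek letter elements]{Smith--Toda complexes and Greek letter elements\\ at the primes greater than $3^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Greek letter elements whose products were studied by Kato and Shimomura come from the Smith--Toda complexes $V(n)$ with $n\le 3$. We show that $V(n)$ exists for every $n$ at every prime $p>3^n$. At these primes, the $n$-th Greek letter elements $\al^{(n)}_t$ therefore survive to the stable homotopy groups of spheres. They are nontrivial for all $t$ outside at most $n$ residue classes modulo $p$. We obtain $v_{n+1}$ from $v_n$ by applying a power operation in a universal example.
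\end{abstract}

\maketitle

\section{Introduction}

The alpha, beta and gamma families are all made by iterating a self-map of a Smith--Toda complex. Here, a Smith--Toda complex $V(n)$ is a finite $p$-local spectrum with Brown--Peterson homology $BP_*/I_{n+1}$, for $I_{n+1}=(p,v_1,\dots,v_n)$. Adams \cite{ad}, Smith \cite{sm} and Toda \cite{to} constructed $V(1)$, $V(2)$ and $V(3)$ at $p\ge3$, $p\ge5$ and $p\ge7$, respectively. Miller, Ravenel and Wilson \cite{mrw} defined $n$-th Greek letter elements in the Adams--Novikov $E_2$-term for every $n$, and Shimomura and Yokotani \cite{sy} realized them in the $E(n)$-local sphere at large primes. In the sphere itself, work on these elements, such as that of Kato and Shimomura \cite{ks} on their products, stopped at $n=3$ for want of $V(n)$. The prime has to grow with $n$, since Nave \cite{na} showed that $V((p+1)/2)$ does not exist for $p\ge7$.

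Two recent preprints of OpenAI construct $V(4)$ at the prime $1009$ \cite{oa1}, and $V(n)$ at some prime depending on $n$ \cite{oa2}. Angeltveit \cite{an} extended the first result to all $p\ge11$. The second uses ultrafilters, and its statement gives no bound on the prime; Angeltveit remarks that it ought to hold at all sufficiently large primes. We prove the following, without using these papers.

\begin{theorem}\label{main}
Let $n\ge1$ and $p>3^n$. Then $V(n)$ exists. More precisely, there are finite spectra $V(-1)=S,V(0),\dots,V(n)$ and cofiber sequences
$$
\Si^{2p^c-2}V(c-1)\xrightarrow{\ v_c\ }V(c-1)\xrightarrow{\ i_c\ }V(c)\xrightarrow{\ j_c\ }\Si^{2p^c-1}V(c-1)\qquad(0\le c\le n)
$$
inducing $0\to BP_*/I_c\xrightarrow{v_c}BP_*/I_c\to BP_*/I_{c+1}\to0$, where $v_0=p$. If $2p>3^{n+2}$, then $V(n)$ is a homotopy associative and commutative ring spectrum.
\end{theorem}

For example, $V(5)$ exists at every prime $p\ge251$. Let $\al^{(n)}_t\in E_2^n(S)$ denote the $n$-th Greek letter element, which is the image of $v_n^t$ under the connecting homomorphisms of the first $n$ of these short exact sequences.

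\begin{theorem}\label{greek}
Let $n\ge1$ and $p>3^n$. For every $t>0$, the element $\al_t^{(n)}$ is a permanent cycle, represented by
$$
j_0\cdots j_{n-1}\,v_n^t\,i_{n-1}\cdots i_0\in\pi_*(S)
$$
of dimension $2t(p^n-1)-\sum_{c<n}(2p^c-1)$. This homotopy element has order exactly $p$ for all $t$ outside at most $n$ residue classes modulo $p$.
\end{theorem}

\begin{remark}
The idea that a power operation carries $v_c$ to $v_{c+1}$ is an old one. It is the content of Steinberger's formula in the dual Steenrod algebra \cite[III.2.3]{bmms}, which we use, and it underlies the work of Mahowald and Ravenel \cite{mr} on root invariants. The difficulty is to make the operation produce a homotopy element of $V(c)$. We regard the attaching maps of $V(c)$ as the generators of a multigraded $E_\infty$-ring. Over this ring, the element we need lies less than $2p-3$ dimensions above the bottom cell of its weight, and so no element of positive dimension of $\pi_*(S)$ can obstruct it. It is then supplied by the Tate-valued Frobenius of Nikolaus and Scholze \cite{ns}.
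\end{remark}

Throughout, we fix $n\ge1$ and a prime $p>3^n$, and all spectra are $p$-local. We put
$$
q=2p-2,\qquad d_c=2p^c\qquad\text{and}\qquad W_c=1+3+\dots+3^c=(3^{c+1}-1)/2.
$$
We write $H=H\Z_{(p)}$ and $k=H\F_p$, and $H_*$ is mod $p$ homology. A spectrum is $m$-connective if its homotopy groups vanish below dimension $m$.

\section{Cell attachments revisited}

Let $\Gamma$ be the free abelian group on $\ep_0,\ep_1,\dots$, whose elements we call \emph{weights}. Define $d\colon\Gamma\to\Z$ by $d(\ep_c)=d_c$, and put $\ep_E=\sum_{a\in E}\ep_a$ for a finite set $E$. A filtered graded spectrum $X$ consists of sequences $F_0X_\ga\to F_1X_\ga\to\cdots$ for $\ga\in\Gamma$; we set $F_u=0$ for $u<0$. An \emph{algebra} is an $E_\infty$-algebra in the $\infty$-category of these objects under Day convolution. Equivalently, it is a lax symmetric monoidal functor from $\N\times\Gamma$ to spectra \cite{gl}. Hence a lax symmetric monoidal endofunctor of spectra, applied to each $F_uX_\ga$, takes algebras to algebras.

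An unfiltered object is given the constant filtration. We write $X^\infty=\operatorname{colim}_uF_uX$, and we forget the weights by summing over $\Gamma$. Both operations are symmetric monoidal and preserve colimits. Everything in this section has an evident ungraded version. The free algebra functor is $\Sym=\bigvee_jD_j$.

For an algebra $A$ and $f\in\pi_mF_wA_\ga$, let $X$ be the sphere $S^m$ placed in weight $\ga$ and in the filtrations $\ge w$, and put
$$
A\mm f=A\sm_{\Sym(X)}S.
$$
An extension of an algebra map $A\to A'$ over $A\mm f$ is the same as a null-homotopy of the image of $f$ in $F_wA'_\ga$. In particular, it exists and is unique if $A'$ vanishes in weight $\ga$.

\begin{lemma}\label{cone}
If $m$ is even and $w\ge1$, then for $u<p$ there are cofiber sequences
$$
\Si^mF_{u-w}A_{\de-\ga}\xrightarrow{\ f\ }F_uA_\de\longrightarrow F_u(A\mm f)_\de,
$$
natural in $A$ and $u$, and linear over $F_0A$.
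\end{lemma}

\begin{proof}
Since $m$ is even, the product $X\sm D_{j-1}X\to D_jX$ is an equivalence for $0<j<p$. The fiber of the map $\Sym(X)/X\to S$ is therefore a $\Sym(X)$-module which vanishes in the filtrations below $p$. The functor $A\sm_{\Sym(X)}-$ preserves this property.
\end{proof}

A \emph{tower} over an unfiltered algebra $R$ is a sequence of algebras
$$
A_{-1}=R,\qquad A_c=A_{c-1}\mm f_c\quad\text{with}\quad f_c\in\pi_{d_c-2}F_{3^c}(A_{c-1})_{\ep_c}.
$$
Suppose that $W_c<p$. By Lemma \ref{cone} and induction, $F_uA_c$ does not depend on $u$ for $W_c\le u<p$. We denote this $R$-module by $|A_c|$. Multiplication by $f_c$ gives a cofiber sequence
\begin{equation}\label{cof}
\Si^{d_c-2}|A_{c-1}|\xrightarrow{\ f_c\ }|A_{c-1}|\longrightarrow|A_c|.
\end{equation}
Thus $|A_c|$ is a finite $R$-module, with one cell of weight $\ep_E$ and dimension $d(\ep_E)-|E|$ for each subset $E$ of $\{0,\dots,c\}$. The product of $A_c$ gives $|A_c|$ a unital and homotopy commutative multiplication if $2W_c<p$, which is homotopy associative if $3W_c<p$. Notice that $2W_c<3^{c+1}<p$ for $c<n$.

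We define a universal tower $K_c$ over a graded $E_\infty$-ring $U_c$ for $c<n$, starting from $U_{-1}=K_{-1}=S$. Let $M_c$ be the $U_{c-1}$-linear dual of $|K_{c-1}|$, suspended $d_c-2$ times and shifted by the weight $\ep_c$, and put $U_c=\Sym_{U_{c-1}}(M_c)$. The coevaluation of $|K_{c-1}|$ is an element
$$
f_c\colon S^{d_c-2}\longrightarrow M_c\sm_{U_{c-1}}|K_{c-1}|\longrightarrow F_{3^c}(U_c\sm_{U_{c-1}}K_{c-1})
$$
of weight $\ep_c$, and we put $K_c=(U_c\sm_{U_{c-1}}K_{c-1})\mm f_c$. The next lemma follows from the freeness of $U_c$ and duality.

\begin{lemma}\label{univ}
Let $U_{c-1}\to R$ be a map of $E_\infty$-rings. Taking the image of $f_c$ gives a bijection between the homotopy classes of extensions $U_c\to R$ and the elements $f\in\pi_{d_c-2}(R\sm_{U_{c-1}}|K_{c-1}|)$. Under it, $R\sm_{U_c}K_c\simeq(R\sm_{U_{c-1}}K_{c-1})\mm f$. For graded maps, the same holds with $f$ of weight $\ep_c$. \qed
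\end{lemma}

\begin{lemma}\label{narrow}
Let $0\le c<n$.
\begin{enumerate}
\item $K_c^\infty$ vanishes in the weights whose coordinates have positive sum.
\item Let $E\subset\{0,\dots,c-1\}$ and $\ga=p(\ep_c-\ep_E)$. Then $|K_c|_\ga$ is of finite type and $(d(\ga)-b_c)$-connective, where $b_c=\binom{c+1}2+3\cdot2^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
We say that a class of dimension $m$ and weight $\de$ has \emph{offset} $m-d(\de)$. The module $M_c$ has a cell $x_{E',c}$ of weight $\ep_c-\ep_{E'}$ and offset $|E'|-2$ for each $E'\subset\{0,\dots,c-1\}$. The dual of the unit of $|K_{c-1}|$ is the projection of $M_c$ onto the top cell $x_{\emptyset,c}$. Let $M_c'$ be its fiber. The projection sends $f_c$ to $x_{\emptyset,c}\cdot1$.

(1) The element $f_c$ splits this projection after extending scalars to $K_{c-1}^\infty$. Therefore $K^\infty_c\simeq K^\infty_{c-1}\sm_{U_{c-1}}\Sym_{U_{c-1}}(M'_c)$. Every cell of $M'_c$ has a weight with coordinate sum $1-|E'|\le0$, and the claim follows by induction.

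(2) Give $M_c$ an auxiliary increasing filtration, with $M'_c$ in degree $0$ and the top cell in degree $1$. This induces a filtration of $U_c$. In \eqref{cof}, the map $f_c$ raises this filtration by one and induces multiplication by $x_{\emptyset,c}$ on the associated graded object. Next filter $M_c'$ by its cells, and then repeat the process for $|K_{c-1}|$. All these filtrations are exhaustive and indexed by $\N$. So it suffices to prove the claim for the resulting associated graded object
$$
Y=\bigwedge_{a\le c}\Big(\Sym(x_{\emptyset,a})/x_{\emptyset,a}\ \sm\bigwedge_{E'\ne\emptyset}\Sym(x_{E',a})\Big).
$$

By \cite[I.4.1]{clm}, $H_*\Sym(x)$ is the free graded commutative algebra on $x$ and on certain iterated Dyer--Lashof operations on $x$. In the latter, each operation $\beta^eQ^s$ is applied to a class $z$ with $2s>\dim z$. Such an operation multiplies the weight by $p$. Its value has dimension at least $p\dim z+p-2$, and at least $p\dim z+2p-3$ if $\dim z$ is even. A single operation on $x_{E',a}$ therefore has offset at least $-3$. A generator involving $r\ge1$ operations has offset at least $-3p^{r-1}$, and it has length $p^r$, that is, it lies in $D_{p^r}$.

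The classes $x_{\emptyset,a}$ themselves do not occur in the monomial basis of $H_*Y$. The only other $x_{E',a}$ of negative offset are the $\binom{c+1}2$ classes with $|E'|=1$, which are exterior and have offset $-1$. Hence a monomial of total length $\ell$ has offset at least $-\binom{c+1}2-3\ell/p$.

Take a monomial of weight $\ga$, and let $\ell_a$ be its length in the variables $x_{E',a}$ with second index $a$. The coefficient of $\ep_c$ shows that $\ell_c=p$. For $a<c$, the coefficient of $\ep_a$ in $\ga$ is not positive, so that $\ell_a\le\ell_{a+1}+\dots+\ell_c$. Thus $\ell\le2^cp$. This gives the connectivity. It also shows that $Y_\ga$ is a finite wedge of spectra of finite type.
\end{proof}

\section{The Frobenius map}

Consider the groups $G=C_p\rtimes\F_p^\times\subset N=C_{p^\infty}\rtimes\F_p^\times$, where $\F_p^\times$ acts through the roots of unity in $\Z_p$. For a spectrum $X$, put
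$$
T(X)=(H\sm X)^{tG}\qquad\text{and}\qquad P(X)=X\times_{H\sm X}(H\sm X)^{hN},
$$
with trivial actions. These are exact, lax symmetric monoidal functors (see \cite[I.3.1]{ns} for the Tate construction), and there are lax symmetric monoidal transformations $X\leftarrow P(X)\to T(X)$. We have $\pi_*T(S)=\F_p[\la^{\pm1}]$ with $\la$ of dimension $-q$.

Let $V_0=S\mm p$, where $p$ has weight zero and filtration one. Then $F_uV_0=S/p$ for $0<u<p$. A null-homotopy of $p$ gives an algebra map $V_0\to T(S)$, and hence a natural map
\begin{equation}\label{window}
P(X)\sm S/p\longrightarrow T(X).
\end{equation}

\begin{lemma}\label{range}
If $X$ is $m$-connective and of finite type, then the cofiber of \eqref{window} is $(m+q-1)$-connective.
\end{lemma}

\begin{proof}
The cofiber of $P(X)\to(H\sm X)^{hN}$ is that of $X\to H\sm X$. It is $(m+q)$-connective, since $\pi_i(S)=0$ for $0<i<q-1$. It remains to consider the map $M^{hN}\sm S/p\to M^{tG}$, which is natural in the $H$-module $M$. For $M=H$, it induces the inclusion $\F_p[\la]\subset\F_p[\la^{\pm1}]$, and its cofiber is $q$-connective. So the cofiber is $(m+q)$-connective for an $m$-connective perfect module, and in particular for each Postnikov section of $H\sm X$. Both sides commute with the limit of the Postnikov tower \cite[I.2.6]{ns}, and this limit lowers the connectivity by at most one.
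\end{proof}

Regard $G$ as the affine subgroup of $\Si_p$, and note that $(-)^{tG}=((-)^{tC_p})^{h\F_p^\times}$ on $p$-local spectra. We use the following from \cite[III.1, III.3, IV.1]{ns}: there is a lax symmetric monoidal transformation $X\to(X^{\sm p})^{tG}$, the Tate diagonal, which on a suspension spectrum is induced by the diagonal of the space. For an algebra $A$, define the algebra $\Psi A$ by
$$
F_u(\Psi A)_\ga=F_{3u}A_{p\ga}.
$$
For a graded $E_\infty$-ring $U$, the composites $U_\ga\to(U_\ga^{\sm p})^{tG}\to(U_{p\ga})^{tG}\to T(U_{p\ga})$ form a natural map of algebras
$$
\vp\colon U\longrightarrow\Psi T(U).
$$
This is the graded Frobenius (\emph{cf.}\ \cite[Appendix A]{ammn}).

We first compute it on one generator. Let $v$ have dimension $m=d_c-2$, and let $L=D_p(S^m)/S^{pm}$ be the part of length $p$ of $\Sym(v)/v$. Put $e=d_{c+1}-2=pm+q$. The bottom two cells of $L$ form a mod $p$ Moore spectrum in the dimensions $e-1$ and $e$, and the next cell has dimension $e+q-1$.

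\begin{lemma}\label{one}
Suppose that \eqref{window} sends $g\in\pi_e(P(L)\sm S/p)$ to $\la^{-p^c}\vp(v)$, and let $\bar g\in\pi_e(L\sm S/p)$ be the image of $g$. Then the Hurewicz image of $\bar g$ has a nonzero component in $H_e(L)\otimes H_0(S/p)$.
\end{lemma}

\begin{proof}
Let $M=\Si^{e-1}k$ be the bottom Postnikov section of $H\sm L$. The image of $\vp(v)$ in $\pi_*M^{tG}$ is represented by
$$
S^m\sm BG_+\xrightarrow{\ \text{diagonal}\ }(S^m)^{\sm p}_{hG}\simeq D_p(S^m)\longrightarrow M.
$$
By the Thom isomorphism, this is a generator of $H^{q-1}(G;\F_p)$ times an Euler class, which is a unit multiple of $\la^{m/2}$. So it is nonzero in Tate cohomology. It follows that $g$ has a nonzero image in $\pi_e((M\sm S/p)^{hN})$. This group is $\pi_e(M\sm S/p)$, because $M\sm S/p$ has no homotopy above dimension $e$. Hence $\bar g$ is nonzero in the integral homology of $L\sm S/p$. That homology is killed by $p$, and so $\bar g$ is nonzero in mod $p$ homology as well. The Bockstein annihilates spherical classes and is injective on the other summand $H_{e-1}(L)\otimes H_1(S/p)$, and the lemma follows.
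\end{proof}

Put $R_c=P(K_c)\sm V_0$ for $-1\le c<n$. It has algebra maps to $K_c\sm V_0$ and to $T(K_c)$.

\begin{proposition}\label{lift}
There are algebras $B_{-1}=R_{-1}$ and, for $0\le c<n$,
$$
B_c^-=R_c\sm_{R_{c-1}}B_{c-1},\qquad B_c=B_c^-\mm g_c\quad\text{with}\quad g_c\in\pi_{d_{c+1}-2}F_{3^{c+1}}(B_c^-)_{p\ep_c},
$$
with the following properties. Write $\wt B_c^-$ and $\wt B_c$ for the base changes along $R_c\to T(K_c)$. Then the Frobenius of $U_c$ extends to algebra maps
$$
\vp_c^-\colon U_c\sm_{U_{c-1}}K_{c-1}\to\Psi\wt B_c^-\qquad\text{and}\qquad\vp_c\colon K_c\to\Psi\wt B_c,
$$
and the image of $g_c$ in $\wt B_c^-$ is $\la^{-p^c}\vp_c^-(f_c)$.
\end{proposition}

\begin{proof}
Let $\vp_{-1}$ be the unit. Suppose that we have $B_{c-1}$ and a map $\vp_{c-1}$ of $U_{c-1}$-algebras. By naturality of the Frobenius, $\vp_{c-1}$ induces $\vp_c^-$. Put $w=3^{c+1}$, so that $w<p$. We have the element
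$$
\la^{-p^c}\vp_c^-(f_c)\in\pi_{d_{c+1}-2}F_w(\wt B_c^-)_{p\ep_c}.
$$

Let $C$ be the cofiber of $F_w(B_c^-)_{p\ep_c}\to F_w(\wt B_c^-)_{p\ep_c}$. The two algebras are obtained from $R_c$ and $T(K_c)$ by killing $g_0,\dots,g_{c-1}$. By Lemma \ref{cone}, $C$ has a finite filtration with one quotient for each $E\subset\{0,\dots,c-1\}$. This quotient is the $(d(p\ep_E)-|E|)$-fold suspension of the cofiber of
$$
F_u(R_c)_\ga\longrightarrow F_uT(K_c)_\ga\qquad\text{for}\quad\ga=p(\ep_c-\ep_E)\quad\text{and}\quad u=w-\sum_{a\in E}3^{a+1}.
$$
Since $W_c<u<p$, we have $F_{u-1}K_c=F_uK_c=|K_c|$, and the displayed map is \eqref{window} for $X=|K_c|_\ga$. Lemmas \ref{narrow} and \ref{range} show that $C$ is $(d_{c+1}-c-b_c+q-1)$-connective. Now
$$
c+b_c=c+\tbinom{c+1}2+3\cdot2^c\le2\cdot3^{c+1}\le q.
$$
Thus $\pi_{d_{c+1}-2}(C)=0$, and our element has a lift $g_c$. The image of $\vp_c^-(f_c)$ in $F_w\wt B_c$ is then null, and so $\vp_c^-$ extends over $K_c$.
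\end{proof}

\section{$v_{c+1}$ in the homotopy of $V(c)$}

We construct an ungraded tower $V_c=V_{c-1}\mm\bar f_c$ over $V_{-1}=S$ for $c\le n$, beginning with $\bar f_0=p$. Along with $V_c$, we construct
\begin{itemize}
\item a map $\sigma\colon U_{c-1}\to S$ with an equivalence $S\sm_{U_{c-1}}K_{c-1}\simeq V_{c-1}$, and
\item a map $\theta\colon B_{c-1}\to V_c$ extending $R_{c-1}\to K_{c-1}\sm V_0\to V_c$.
\end{itemize}
These are maps of ungraded algebras, and there is nothing to choose for $c=0$. Suppose that they are given for some $c<n$. By Lemma \ref{univ}, the element $\bar f_c$ extends $\sigma$ over $U_c$ in such a way that $S\sm_{U_c}K_c\simeq V_c$ under $V_{c-1}$. The resulting map $R_c\to K_c\sm V_0\to V_c$ agrees with $\theta$ on $R_{c-1}$, and the two define a map $B_c^-\to V_c$. Let
$$
\bar f_{c+1}\in\pi_{d_{c+1}-2}F_{3^{c+1}}V_c=\pi_{2p^{c+1}-2}|V_c|
$$
be the image of $g_c$, and put $V_{c+1}=V_c\mm\bar f_{c+1}$. Then $B_c^-\to V_c$ extends to $\theta\colon B_c\to V_{c+1}$, which completes the induction.

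It remains to identify these elements. By Lemma \ref{cone}, $F_{3^c}V_c$ is $|V_{c-1}|$ with one $(d_c-1)$-cell attached by $\bar f_c$. For $c\ge1$, the top cell of $|V_{c-1}|$ has dimension less than $d_c-2$. Thus $H_{d_c-1}(F_{3^c}V_c)\cong\F_p$ for every $c$. The $E_\infty$-ring $V_c^\infty$ is connective with $\pi_0=\F_p$, and so there is a unique algebra map $V_c\to k$.

\begin{lemma}\label{tau}
For $0\le c\le n$, a generator of $H_{d_c-1}(F_{3^c}V_c)$ maps to an indecomposable element of the dual Steenrod algebra $H_*(k)$.
\end{lemma}

\begin{proof}
This is clear for $c=0$. We assume it for some $c<n$ and prove it for $c+1$. Write $U=U_c$, $K=K_c$, $w=3^{c+1}$ and $e=d_{c+1}-2$, and put $J=K\sm_{P(K)}B_c$. This algebra is obtained from $K\sm V_0$ by killing the images of $g_0,\dots,g_c$, which have the weights $p\ep_0,\dots,p\ep_c$. By Lemma \ref{narrow}(1), the map $K\sm V_0\to K^\infty\sm V_0$ extends uniquely to a graded map
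$$
\rho\colon J\longrightarrow K^\infty\sm V_0.
$$

\emph{Step 1: the leading term of $g_c$.} Let $U'=\Sym(v)$ for $v$ of dimension $d_c-2$ and weight $\ep_c$, and let $K'=U'\mm v$, where $v$ is killed in filtration $3^c$. Both are concentrated in the weights $\N\ep_c$, and $K'^\infty=S$. There is a unique graded map $K_{c-1}\to S$, since all cells of $K_{c-1}$ over $S$ have nonzero weight. By Lemma \ref{univ}, it extends to a graded map $U\sm_{U_{c-1}}K_{c-1}\to U'$ sending $f_c$ to $v$, and this induces $K\to K'$.

The map $R_c\to P(K')\sm V_0$ extends over $B_c^-$, because its target vanishes in the weights $p\ep_a$ for $a<c$. By base change we obtain $\wt B_c^-\to T(K')$. Consider the two composites
\begin{gather*}
U\sm_{U_{c-1}}K_{c-1}\xrightarrow{\vp_c^-}\Psi\wt B_c^-\to\Psi T(K')\qquad\text{and}\\
U\sm_{U_{c-1}}K_{c-1}\to U'\xrightarrow{\vp}\Psi T(U')\to\Psi T(K').
\end{gather*}
They agree on $U$ by naturality of the Frobenius. The remaining cells of the source have the weights $\ep_a$ for $a<c$, in which the target vanishes, and so they are homotopic. Now $F_uK'_{p\ep_c}=L$ for $3^c\le u<p$. It follows that the image $g\in\pi_e(P(L)\sm S/p)$ of $g_c$ satisfies the hypothesis of Lemma \ref{one}. Put $J'=(K'\sm V_0)\mm\bar g$, with $\bar g$ in filtration $w$. By uniqueness of the extensions, we have a commutative square
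\begin{equation}\label{square}
\begin{array}{ccc}
J&\xrightarrow{\ \rho\ }&K^\infty\sm V_0\\
\big\downarrow&&\big\downarrow\\
J'&\longrightarrow&S\sm V_0.
\end{array}
\end{equation}

\emph{Step 2: the effect of $\rho$ in homology.} Let $U\to U'\to k$ be the unique graded maps. Each $f_a$ becomes null over $k$ for weight reasons. So $k\sm_UK$ is the free $k$-algebra on classes $y_a$ ($a\le c$) of dimension $d_a-1$, weight $\ep_a$ and filtration $3^a$. In weight $p\ep_c$, the spectrum $k\sm_UK^\infty$ is therefore $k\sm D_p(S^{d_c-1})$. Its lowest classes are $\beta Q^{p^c}y_c$ and $Q^{p^c}y_c$, of dimensions $e$ and $e+1$. By Lemma \ref{cone}, $F_w(k\sm_UJ)$ has a single cell $y$ of weight $p\ep_c$, namely the one which kills $g_c$. We claim that
\begin{equation}\label{image}
\rho_*(y)=\mu\,Q^{p^c}y_c\otimes1+\nu\,\beta Q^{p^c}y_c\otimes z\qquad\text{with }\mu\ne0,
\end{equation}
where $z$ generates $H_1(S/p)$.

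Only $\mu\ne0$ needs proof. Apply $k\sm_U-$ to the top row of \eqref{square} and $k\sm_{U'}-$ to the bottom row. All weights are now nonnegative. The vertical maps only collapse cells of the weights $\ep_a$ and $p\ep_a$ with $a<c$, so they are equivalences in weight $p\ep_c$, and we may compute in the bottom row. Let $Z$ be the fiber of $U'/v\to S$. It is a $U'$-module whose lowest weight is $p\ep_c$, where it equals $L$. In filtration $w$, we have a map of cofiber sequences of $U'$-modules
$$
\begin{array}{ccccc}
\Si^eU'&\xrightarrow{\ \bar g\ }&U'/v\sm S/p&\longrightarrow&F_wJ'\\
\big\downarrow&&\big\|&&\big\downarrow\\
Z\sm S/p&\longrightarrow&U'/v\sm S/p&\longrightarrow&S\sm S/p,
\end{array}
$$
in which $\Si^eU'$ is generated in weight $p\ep_c$. Apply $k\sm_{U'}-$ and take the part of weight $p\ep_c$. The middle terms vanish, and so the right vertical map is the suspension of the left one. The latter is the Hurewicz image $\Si^ek\to k\sm L\sm S/p$ of $\bar g$. Lemma \ref{one} now gives $\mu\ne0$.

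\emph{Step 3: return to the sphere.} Forget the weights. The composite $U\xrightarrow{\sigma}S\to k$ is homotopic to the map used in Step 2. Indeed, both send $f_0$ to zero, and for $1\le a\le c$ the extension from $U_{a-1}$ to $U_a$ is unique by Lemma \ref{univ}, since $H_{d_a-2}|V_{a-1}|=0$. Put $\bar J=S\sm_UJ$, formed with $\sigma$. Then \eqref{image} describes the map $\bar J\to V_c^\infty\sm V_0$ on a class $y\in H_{e+1}(F_w\bar J)$, and $y_c$ comes from a generator of $H_{d_c-1}(F_{3^c}V_c)$.

The map $\theta$ induces $\bar J\to V_{c+1}$. The two algebra maps
$$
\bar J\to V_{c+1}\to k\qquad\text{and}\qquad\bar J\to V_c^\infty\sm V_0\to k
$$
are homotopic, because $\bar J^\infty$ is connective with $\pi_0=\F_p$. By induction, $y_c$ maps to a nonzero multiple of the conjugate Milnor generator $\bar\tau_c$ modulo decomposables. Steinberger \cite[III.2.3]{bmms} showed that $Q^{p^c}\bar\tau_c=\bar\tau_{c+1}$, and $Q^{p^c}$ preserves decomposables by the Cartan formula. Hence \eqref{image} shows that $y$ maps to a nonzero multiple of $\bar\tau_{c+1}$ modulo decomposables. The image of $y$ in $H_{e+1}(F_wV_{c+1})$ is the required generator.
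\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $V(c)=|V_c|$ for $c<n$. These spectra have unital multiplications, and $V(c)$ is the cofiber of multiplication by $\bar f_c$ on $V(c-1)$ by \eqref{cof}. Define $V(n)$ to be the cofiber of multiplication by $\bar f_n$ on $V(n-1)$.

We have $V(0)=S/p$. Let $1\le c\le n$, and suppose that the unit induces $BP_*V(c-1)\cong BP_*/I_c$. The Hurewicz image of $\bar f_c$ in $BP_{2p^c-2}V(c-1)$ is a multiple of $v_c$. If it were zero, then the generator of $H_{d_c-1}(F_{3^c}V_c)$ would lift to $BP$-homology. Its image in $H_*(k)$ would then be zero, since $BP_*(k)$ is concentrated in even dimensions. This contradicts Lemma \ref{tau}. So a unit multiple of our self-map induces $v_c$, and $BP_*V(c)\cong BP_*/I_{c+1}$.

Finally, $2p>3^{n+2}$ implies $3W_n<p$. In this case $V(n)\simeq|V_n|$, which is a homotopy associative and commutative ring spectrum.
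\end{proof}

\section{Greek letter elements}

Let $\de\colon\F_p[v_n]\to E_2^n(S)$ be the composite of the connecting homomorphisms, so that $\al_t^{(n)}=\de(v_n^t)$. Kato and Shimomura \cite{ks} detect $\ga_t$ in the cohomology of the third Morava stabilizer algebra, where its image is a cubic polynomial in $t$. For our purpose, an abelian subgroup of the stabilizer group is enough.

Let $\Phi$ be the formal group law over $\F_p$ with $v_n=1$ and $v_i=0$ for $i\ne n$. For $1\le i\le n$, let $s_i$ be its strict automorphism with $t_i(s_i)=1$ and $t_j(s_i)=0$ for the other $j>0$. This is $x+_\Phi x^{p^i}$ or its inverse, according to convention. The series $x+_\Phi x^{p^i}$ are polynomials in the endomorphism $x^p$, and so the $s_i$ commute. Evaluation of cobar cochains gives a homomorphism
$$
r\colon E_2^n(S)\longrightarrow H^n(\Z^n;\F_p)=\F_p .
$$

\begin{lemma}\label{poly}
The value $r(\al_t^{(n)})$ is a polynomial in $t$ over $\F_p$ of degree exactly $n$.
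\end{lemma}

\begin{proof}
Forget the internal grading. The ideal $\mathfrak n=(p,v_1,\dots,v_{n-1},v_n-1)$ is invariant and is generated by a regular sequence. Each connecting homomorphism therefore lowers the $\mathfrak n$-adic filtration by at most one. Since $r$ factors through the reduction modulo $\mathfrak n$,
$$
r(\al_t^{(n)})=\sum_{j=0}^n\binom tj\,r\de\big((v_n-1)^j\big).
$$
As $n<p$, it suffices to show that the coefficient for $j=n$ is not zero, and it may be computed in the associated graded complexes.

Let $a_0,\dots,a_n$ be the classes in $\mathfrak n/\mathfrak n^2$ of the given generators. We have $\eta_R(v_j)\equiv\sum_{i\le j}v_it_{j-i}^{p^i}$ modulo $I_n^2$ for $j\le n$ by \cite[4.3.1]{ra}. So the associated graded comodule of $BP_*/I_c$ restricts to $A_c=\F_p[a_c,\dots,a_n]$ with the action $s_i(a_j)=a_j+a_{j-i}$, where $a_l=0$ for $l<c$. The cohomology of $\Z^n$ with these coefficients is that of the Koszul complex $A_c\otimes\Lambda(h_1,\dots,h_n)$, with differential $\sum(s_i-1)h_i$.

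We claim that the first $n-c$ connecting homomorphisms send $a_n^n$ to $\pm m_ch_1\cdots h_{n-c}$, where $m_c\in A_c$ has degree $c$ and contains $a_n^c$ with coefficient $n!/c!$. This is clear for $c=n$. On $A_c$, the element $s_i$ acts trivially for $i>n-c$, while $s_{n-c}$ sends $a_n$ to $a_n+a_c$ and fixes the other variables. Thus we may take $m_c=(s_{n-c}-1)m_{c+1}/a_c$, which is congruent to $\partial m_{c+1}/\partial a_n$ modulo $a_c$. This proves the claim, and $m_0=n!\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{greek}]
By Theorem \ref{main}, $v_n^t\in E_2^0(V(n-1))$ is represented by $v_n^ti_{n-1}\cdots i_0$. The Geometric Boundary Theorem \cite[2.3.4]{ra}, applied $n$ times, gives the first statement. The homotopy element factors through $i_0$, and so it is killed by $p$. By Lemma \ref{poly}, $\al_t^{(n)}$ is nonzero in the $E_2$-term for all $t$ outside at most $n$ residue classes. The Adams--Novikov differentials $d_r$ vanish for $2\le r\le q$, and $n\le q$. Hence no differential hits the $n$-line, and the homotopy element is essential for these $t$.
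\end{proof}

\section{Remarks}

\subsection{On the bound}
The size of the prime enters the construction in two places. Lemma \ref{cone} describes only the filtrations below $p$, and $g_{n-1}$ has filtration $3^n$. The lift in Proposition \ref{lift} needs $c+b_c\le q$ for $c<n$, which is a weaker condition. Both conditions are exponential, because we allow the attaching map of each new cell to involve all the earlier cells.

The bound is not sharp: the results of \cite{ad,sm,to,an} are better for $n\le4$. We have not determined the least prime at which $V(n)$ exists. By Theorem \ref{main} and Bertrand's postulate, it is less than $2\cdot3^n$.

\subsection{On the exceptional residue classes}
For $n=3$, the formula of \cite{ks} for the image of $\ga_t$ restricts to $\pm t(t-1)(t-2)$. A root of the polynomial in Lemma \ref{poly} only means that $r$ does not detect the element. Indeed, every $\ga_t$ with $t>0$ is nontrivial \cite{mrw}.

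\begin{thebibliography}{99}

\bibitem{ad} J. F. Adams, \emph{On the groups $J(X)$, IV}, Topology \textbf{5} (1966), 21--71.

\bibitem{an} V. Angeltveit, \emph{The Smith--Toda complex $V(4)$ exists for $p\ge11$}, arXiv:2610.23215.

\bibitem{ammn} B. Antieau, A. Mathew, M. Morrow and T. Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. \textbf{171} (2022), 3707--3806.

\bibitem{bmms} R. R. Bruner, J. P. May, J. E. McClure and M. Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. \textbf{1176}, Springer, 1986.

\bibitem{clm} F. R. Cohen, T. J. Lada and J. P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. \textbf{533}, Springer, 1976.

\bibitem{gl} S. Glasman, \emph{Day convolution for $\infty$-categories}, Math. Res. Lett. \textbf{23} (2016), 1369--1385.

\bibitem{ks} R. Kato and K. Shimomura, \emph{Products of Greek letter elements dug up from the third Morava stabilizer algebra}, Algebr. Geom. Topol. \textbf{12} (2012), 951--961.

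\bibitem{mr} M. E. Mahowald and D. C. Ravenel, \emph{The root invariant in homotopy theory}, Topology \textbf{32} (1993), 865--898.

\bibitem{mrw} H. R. Miller, D. C. Ravenel and W. S. Wilson, \emph{Periodic phenomena in the Adams--Novikov spectral sequence}, Ann. of Math. \textbf{106} (1977), 469--516.

\bibitem{na} L. S. Nave, \emph{The Smith--Toda complex $V((p+1)/2)$ does not exist}, Ann. of Math. \textbf{171} (2010), 491--509.

\bibitem{ns} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018), 203--409.

\bibitem{oa1} OpenAI, \emph{A finite Smith--Toda complex $V(4)$ at the prime $1009$}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{oa2} OpenAI, \emph{Finite Smith--Toda complexes at varying primes}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{ra} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, second edition, AMS Chelsea Publishing, 2004.

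\bibitem{sy} K. Shimomura and M. Yokotani, \emph{Existence of the Greek letter elements in the stable homotopy groups of $E(n)_*$-localized spheres}, Publ. Res. Inst. Math. Sci. \textbf{30} (1994), 139--150.

\bibitem{sm} L. Smith, \emph{On realizing complex bordism modules}, Amer. J. Math. \textbf{92} (1970), 793--856.

\bibitem{to} H. Toda, \emph{On spectra realizing exterior parts of the Steenrod algebra}, Topology \textbf{10} (1971), 53--65.

\end{thebibliography}

\end{document}
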